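\documentclass{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\newcommand{\GG}{\mathcal G}\newcommand{\KK}{\mathcal K}
\newcommand{\VV}{\mathcal V}\newcommand{\EE}{\mathcal E}
\newcommand{\kb}{\overline k}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Pic}{Pic}
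\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ord}{ord}

\title{Rational points on forms of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine $R$-equivalence on forms of smooth projective spherical varieties over two kinds of local fields. Over a $p$-adic field with $p$ odd, we prove that it always coincides with rational equivalence and with Brauer equivalence. Over $\C((s))((t))$ the Brauer group no longer suffices. For inner forms, we identify the $R$-equivalence classes with the Kempe classes of a finite colouring problem, and we show that the four-colouring problem of every graph occurs.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be a field of characteristic zero and let $G$ be a connected reductive $k$-group. A geometrically integral normal $G$-variety $X$ is a \emph{form of a spherical variety} if a Borel subgroup of $G_{\kb}$ has a dense orbit in $X_{\kb}$. Moser-Jauslin and Terpereau \cite{MJT} decided when real forms of horospherical varieties exist. Together with \cite{Hur,Wed,BG}, their work describes forms in terms of combinatorial data and Galois cohomology. This article is about the rational points of these forms.

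Assume that $X$ is smooth and projective. Two points of $X(k)$ are \emph{$R$-equivalent} if they are joined by a chain of $k$-morphisms $\P^1\to X$ meeting at $k$-points. They are \emph{rationally equivalent} if they have the same class in $\CH_0(X)$. They are \emph{Brauer equivalent} if every element of $\Br(X)$ takes the same value at both. Each of these relations implies the next. The set $X(k)/R$ is a stable birational invariant, and the Brauer group is the standard tool for computing it.

Our first result says that this tool is complete over $p$-adic fields. There is no hypothesis on the group or on the generic stabilizer.

\begin{theorem}\label{th:1}
Let $k$ be a finite extension of $\Q_p$ with $p$ odd, and let $X$ be a smooth projective form of a spherical variety over $k$. Then $R$-equivalence, rational equivalence and Brauer equivalence coincide on $X(k)$. If $G$ is an inner form of a split group, or if $X_{\kb}$ is wonderful, then any two points of $X(k)$ are $R$-equivalent.
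\end{theorem}

Now let $k=\C((s))((t))$. Like a $p$-adic field with $p$ odd, this field has four square classes and Brauer group $\Q/\Z$, and the known formulas for $R$-equivalence on connected linear groups are the same over both. For spherical varieties the answer is quite different.

A \emph{colouring system} consists of a split torus $T$, characters $\chi_1,\dots,\chi_m$ of $T$, and classes $d_1,\dots,d_m\in k^*/k^{*2}$. A \emph{colouring} is an element $c$ of the finite group $T(k)/T(k)^2$ such that $d_i\chi_i(c)\neq1$ for all $i$. Two colourings $c,c'$ differ by a \emph{Kempe move} if $c'=c\,\lambda(x)$ for some cocharacter $\lambda$ of $T$ and some $x\in k^*$. The classes of the equivalence relation generated by these moves are the \emph{Kempe classes}. In \S\,\ref{sec:standard} we attach a colouring system to every inner form having a rational point.

\begin{theorem}\label{th:2}
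Let $k=\C((s))((t))$, let $G$ be an inner form of a split group, and let $X$ be a smooth projective form of a spherical $G$-variety with $X(k)\ne\emptyset$. Then $X(k)/R$ is in bijection with the set of Kempe classes of the colouring system of $X$. Points that are pairwise not $R$-equivalent are linearly independent in $\CH_0(X)/2$.
\end{theorem}

The terminology comes from graph theory. Let $\GG=(\VV,\EE)$ be a finite graph. A \emph{Kempe change} of a proper vertex colouring exchanges two colours on one connected component of the subgraph spanned by the vertices having these colours. Let $Q$ be the quaternion division algebra over $k$, and put
\[
W_\GG=\bigl\{(a,z)\in\Gm^\VV\times Q^\EE\ \bigm|\ \Trd z_e=0,\ z_e^2=a_ua_v\ \text{ for each edge } e=\{u,v\}\bigr\}.
\]
This is a spherical homogeneous space of $\Gm^\VV\times\PGL_1(Q)^\EE$. Let $X_\GG$ be a smooth projective equivariant compactification of it.

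\begin{theorem}\label{th:3}
Let $k$ be $\C((s))((t))$ or a $p$-adic field with $p$ odd.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The module $\Pic(X_{\GG,\kb})$ is stably permutation, and $\Br(F)\to\Br(X_{\GG,F})$ is onto for every field $F\supseteq k$.
\item The variety $X_\GG$ has a rational point if and only if $\GG$ is $4$-colourable.
\item Let $k=\C((s))((t))$, and suppose that the $4$-colourings of $\GG$ form $\kappa\ge1$ classes under Kempe changes. Then
\[
|X_\GG(k)/R|=\kappa\qquad\text{and}\qquad \CH_0(X_\GG)\simeq\Z\oplus(\Z/2)^{\kappa-1}.
\]
\end{enumerate}
\end{theorem}

The number $\kappa$ is unbounded (Example~\ref{ex:frozen}). Thus forms of spherical varieties can have arbitrarily many $R$-equivalence classes that neither the Picard module nor the Brauer group detects. Part (ii) also shows that deciding whether a form has a $\Q_3$-point is NP-hard.

\begin{remark}
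We have not proved Theorem~\ref{th:1} for $p=2$. Over $\R$, a smooth horospherical form with a real point is rational (Remark~\ref{rk:horo}). We were unable to decide whether this holds for all spherical varieties.
\end{remark}

The closest earlier results are the following.
\begin{itemize}[leftmargin=*]
\item Theorem~\ref{th:1} is due to Colliot-Th\'el\`ene and Sansuc for tori \cite{CTS}, and we use their result. For connected linear groups over the fields considered here, $R$-equivalence is computed by the Picard module of a compactification \cite{CGP,BK}.
\item For homogeneous spaces with connected stabilizers, Colliot-Th\'el\`ene and Kunyavski\u\i\ \cite{CK} bound $X(k)/R$ from below in terms of the Picard module. Finite stabilizers over local fields are studied in \cite{Gil,MB}. The main difficulty below comes from stabilizers which are neither connected nor finite.
\item Points that are Brauer equivalent but not rationally equivalent exist on other geometrically rational varieties \cite{PS}. Scavia, Tschinkel and Zhang \cite{STZ} separate $R$-equivalence classes on conic bundles by valuations of rank two.
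\item Our first reduction follows Knop and Kr\"otz \cite{KK}. The invariant of \S\,\ref{sec:fixed} is in the spirit of the fixed point method \cite{RY} and of Koll\'ar's specialization of zero-cycles \cite{Kol04}.
\end{itemize}

In \S\,\ref{sec:prelim} we collect the results that we quote. In \S\,\ref{sec:standard} we show that $X$ is stably birational to an explicit fibration over a torus. Theorem~\ref{th:1} is proved in \S\,\ref{sec:padic}, by lifting rational curves from this torus. Theorems~\ref{th:2} and~\ref{th:3} are proved in \S\,\ref{sec:laurent}.

\smallskip
\noindent\textbf{Notation.}
We write $Z(M)$ for the centre of a group $M$, $\Res$ for Weil restriction, and $\Trd$ for the reduced trace. If $V$ is a smooth variety, $V^c$ denotes a smooth projective compactification. The letter $\tau$ denotes a coordinate on $\P^1$. Unless stated otherwise, we are in one of two cases:
\begin{enumerate}[label=(\Roman*),leftmargin=*]
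\item $k$ is a $p$-adic field;
\item $k=\C((s))((t))$ and $G$ is an inner form of a split group.
\end{enumerate}
The topology on $k$ is the $p$-adic one in case (I) and the $t$-adic one in case (II).

\section{Preliminaries}\label{sec:prelim}

\subsection{Birational invariance}
In characteristic zero, a rational map between smooth projective varieties induces maps on $R$-equivalence classes and on $\CH_0$. These agree with the rational map on the points where it is defined. They are bijective when the extension of function fields is purely transcendental \cite[Prop.~10]{CTS}, \cite[Ex.~16.1.11]{Ful}, and they are compatible with the Brauer pairing. So the stable birational class of $X$ is all that matters.

Over our fields, every $R$-equivalence class on a smooth projective geometrically rational variety is Zariski dense \cite[Thm.~1.4]{Kol99}; see also \cite{Wit}. In particular it meets every dense open subset. Spherical varieties are geometrically rational, so this applies to them.

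\subsection{Algebras and groups over local fields}
Let $K/k$ be a finite extension. We use the following facts; see \cite{PR} in case (I), and \cite[\S\,4]{BT} and \cite{CGP} in case (II).
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item We have $\Br(K)\simeq\Q/\Z$. Restriction to a finite extension is multiplication by the degree, and index equals exponent.
\item We have $H^1(K,M)=1$ for every simply connected semisimple $K$-group $M$.
\item An anisotropic simply connected absolutely almost simple $K$-group, assumed of inner type in case (II), is isomorphic to $\SL_1(D)$ for a central division algebra $D$. Every $K$-point of $\SL_1(D)$ is $R$-equivalent to $1$.
\end{enumerate}
Over any field, an extension of degree $n$ which splits a central simple algebra of degree $n$ embeds in that algebra.

In case (I) we need two further results.
\begin{enumerate}[label=(F\arabic*),leftmargin=*,resume]
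\item Let $C$ be a smooth projective geometrically integral curve over $K$. The order of the kernel of $\Br(K)\to\Br(K(C))$ is the greatest common divisor of the degrees of the closed points of $C$ (Roquette and Lichtenbaum \cite{Lic}).
\item Let $T$ be a $k$-torus. Two points $a,a'\in T(k)$ are Brauer equivalent on $T^c$ if and only if they are $R$-equivalent. In that case $a'/a$ is a product of elements $N_{E/k}(\lambda(e))$, where $E/k$ is finite, $\lambda$ is a cocharacter of $T_E$, and $e\in E^*$ \cite[\S\S\,5 and 7]{CTS}.
\end{enumerate}

\section{The standard fibration}\label{sec:standard}

In this section $X$ is a smooth projective form of a spherical $G$-variety with $X(k)\neq\emptyset$. The set $X(k)$ is then Zariski dense.

\subsection{Reduction to an anisotropic group}
Let $U$ be the unipotent radical of a minimal parabolic $k$-subgroup of $G$, and let $L$ be a Levi factor.

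\begin{lemma}\label{lem:aniso}
The variety $X$ is birational to $\mathbb A^n\times L/H$ for some $n$ and some reductive spherical $k$-subgroup $H\subseteq L$, not necessarily connected.
\end{lemma}

\begin{proof}
The group $U$ is split unipotent, so $k(X)$ is purely transcendental over $k(X)^U$ by Rosenlicht's theorem. By Weil's regularization theorem, $k(X)^U$ is the function field of an $L$-variety.

If $B_L$ is a Borel subgroup of $L_{\kb}$, then $B_LU$ is a Borel subgroup of $G_{\kb}$. So the $B_L$-invariant rational functions on this variety are constant, and it has an open spherical $L$-orbit. That orbit has a $k$-point because $X(k)$ is dense. Finally, $L$ is anisotropic modulo its centre and so has no nontrivial unipotent $k$-subgroup. Hence the stabilizer is reductive.
\end{proof}

\begin{remark}\label{rk:horo}
This proof works over any field of characteristic zero over which $X(k)$ is dense. If $X$ is horospherical, then $H_{\kb}$ contains a maximal unipotent subgroup of $L_{\kb}$. Being reductive, $H$ contains $[L,L]$, so $L/H$ is a torus. Real tori are rational, and hence so is a smooth real horospherical variety with a real point.
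\end{remark}

We replace $L$ by a finite cover $M\times S$, with $M$ simply connected semisimple and $S$ a torus, and $H$ by its preimage. Let $I$ be the set of simple factors of $M_{\kb}$. By (F3), the factor $i\in I$ is $\SL_1(D_i)$, where $D_i$ is a division algebra of degree $n_i\geq 2$ over the field of definition $K_i$ of $i$. In case (II), $S$ is split and $K_i=k$ for all $i$.

\subsection{Structure of the stabilizer}
Lie algebras are taken over $\kb$. Let $\h$ be the Lie algebra of $H$, and let $\m_i\simeq\mathfrak{sl}_{n_i}$ be that of the factor $i$. For $J\subseteq I$, the projection $\h_J$ of $\h$ to $\bigoplus_{i\in J}\m_i$ is reductive and spherical. In particular
\begin{equation}\label{eq:dim}
\dim\h_J\ \ge\ \sum_{i\in J}n_i(n_i-1)/2 .
\end{equation}

\begin{lemma}\label{lem:factor}
For each $i$, either $\h_i=\m_i$, or $n_i=2b$ and $\h_i\simeq\mathfrak s(\mathfrak{gl}_b\oplus\mathfrak{gl}_b)$ is the centralizer of an element $z_i\in D_i$ with $\Trd z_i=0$ and $z_i^2\in K_i^*$.
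\end{lemma}

\begin{proof}
By Kr\"amer's classification \cite{Kra}, a proper reductive spherical subalgebra of $\mathfrak{sl}_n$ is of one of three kinds:
\begin{itemize}
\item $\mathfrak s(\mathfrak{gl}_b\oplus\mathfrak{gl}_b)$ with $n=2b$;
\item $\mathfrak{so}_n$ or $\mathfrak{sp}_n$ with $n\ge3$;
\item a subalgebra whose standard module is a sum of two simple modules of different dimensions.
\end{itemize}
Now $\h_i$ is defined over $K_i$. In the third case, the projectors onto the two summands descend to nontrivial idempotents of $D_i$, which is impossible. In the second case, the unique involution acting by $-1$ on $\h_i$ descends to $D_i$. Then $D_i$ has exponent $2$, which contradicts $n_i\ge3$ by (F1). In the first case, take for $z_i$ a $K_i$-rational generator of the centre of $\h_i$.
\end{proof}

In the second alternative of the lemma we call $i$ \emph{quadratic}, and we write $C_i$ for the centralizer of $z_i$ in $\SL_1(D_i)$.

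\begin{lemma}\label{lem:glue}
Let $\mathfrak a$ be a simple ideal of $\h$, and let $J$ be the set of indices $i$ such that $\mathfrak a$ has nonzero projection to $\m_i$. Then one of the following holds:
\begin{itemize}
\item $J$ consists of a single quadratic index;
\item $J$ contains no quadratic index, $\h_J\simeq\mathfrak{sl}_n$ is diagonally embedded, and either $|J|\le2$ or $(|J|,n)=(3,2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $J$ contains a quadratic index $i$ and another index $j$. Then $\mathfrak a\simeq\mathfrak{sl}_b$ with $n_i=2b$ and $b\ge2$. If $j$ is quadratic, then $n_j=2b$ and
\[
\dim\h_{\{i,j\}}\le 2(2b^2-1)-(b^2-1)<2b(2b-1).
\]
This contradicts \eqref{eq:dim}.

If $j$ is not quadratic, then $n_j=b$. Choose $\gamma\in\Gal(\kb/K_i)$ exchanging the two eigenvalues of $z_i$. It exchanges the two simple ideals of $\h_i$, so $\gamma\mathfrak a\neq\mathfrak a$. Since $\h_j$ is simple, $\gamma j\ne j$. Therefore
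\[
\dim\h_{\{i,j,\gamma j\}}=2b^2-1<b(2b-1)+b(b-1),
\]
which again contradicts \eqref{eq:dim}.

Finally, if $J$ has no quadratic index, then \eqref{eq:dim} reads $n^2-1\ge|J|\,n(n-1)/2$. This gives the bound on $|J|$.
\end{proof}

\begin{lemma}\label{lem:centre}
Let $i$ be quadratic. If $H$ does not centralize $z_i$, then $z_i\in\h$. In case (II), we always have $z_i\in\h$.
\end{lemma}

\begin{proof}
The centre $\mathfrak z$ of $\h$ lies in $\bigoplus\kb z_i\oplus\operatorname{Lie}(S)$, where the sum runs over the quadratic indices. We claim that $\mathfrak z$ projects onto $\bigoplus\kb z_i$.

Over $\kb$, write $C_i=S(\GL_b\times\GL_b)$ and let $\omega_i$ be the determinant of the first block. If the claim fails, some nontrivial character $\prod\omega_i^{m_i}$ is trivial on the image of $H^0$. Let $\Delta_i^+$ and $\Delta_i^-$ be the $b\times b$ minors formed by the last $b$ rows and, respectively, the first and the last $b$ columns. Their ratio is invariant under left multiplication by upper triangular matrices, and right multiplication by $C_i$ scales it by $\omega_i^2$. So $\prod(\Delta_i^+/\Delta_i^-)^{m_i}$ is a nonconstant function on $(M\times S)/H^0$ invariant under a Borel subgroup. This contradicts sphericity and proves the claim.

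The group $H$ acts on $z_i$ through a character $\varepsilon_i\colon H\to\{\pm1\}$, and trivially on $\operatorname{Lie}(S)$. Decomposing $\mathfrak z$ into eigenspaces shows that $z_i\in\mathfrak z$ whenever $\varepsilon_i\ne1$.

In case (II), apply the same argument to the Galois action on the rational cocharacters of the centre of $H^0$. This action is trivial on the cocharacters of $S$. On those of the centre of $C_i$ it is given by the nontrivial character of $k(z_i)/k$.
\end{proof}

We partition $I$ into \emph{blocks}: the singletons formed by quadratic indices, and the sets $J$ of the second kind in Lemma~\ref{lem:glue}. For a block $J$, let $K_J$ be its field of definition and $M_J$ the product of the corresponding factors. We define $K_J$-groups $H_J\subseteq N_J\subseteq M_J$, with commutative quotient $A_J=N_J/H_J$, as follows.
\begin{itemize}[leftmargin=*]
\item \emph{Diagonal blocks} have no quadratic index. Here $H_J$ is the diagonal form of $\SL_n$ with Lie algebra $\h_J$, and $N_J=Z(M_J)H_J$ is its normalizer. So $A_J=Z(M_J)/Z(H_J)$.
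\item \emph{Norm blocks} are the $J=\{i\}$ with $i$ quadratic and $z_i\notin\h$. Here $H_J=[C_i,C_i]$ and $N_J=C_i$. So $A_J$ is the norm one torus of $K_i(z_i)/K_i$.
\item \emph{Slot blocks} are the $J=\{i\}$ with $i$ quadratic and $z_i\in\h$. Here $H_J=C_i$ and $N_J$ is its normalizer. So $A_J=\mu_2$.
\end{itemize}
Let $H_0$, $N$ and $A$ be the $k$-groups obtained by taking the product over all blocks. The three lemmas give $H_0\subseteq H\subseteq N\times S$. Hence $Z=H/H_0$ is a subgroup of $A\times S$, and it is of multiplicative type. In case (II) there are no norm blocks, and $A$ and $Z$ are diagonalizable over $k$.

\subsection{The fibration and its fibres}
Embed $Z$ in a quasi-trivial torus $P$, which we take to be split in case (II). Put
\[
W=(M/H_0\times S\times P)/Z,\qquad \widetilde T=(A\times S\times P)/Z,\qquad T=\widetilde T/A .
\]
Then $T$ is a torus, split in case (II). The projection $W\to(M\times S)/H$ is a $P$-torsor, so $W$ is stably birational to $X$.

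\begin{definition}
We call the projection
\[
\pi\colon W=(M/H_0\times\widetilde T)/A\longrightarrow T
\]
the \emph{standard fibration} of $X$.
\end{definition}

The morphism $\pi$ is smooth, and $W$ is homogeneous under $M\times\widetilde T^0$. For a field $F\supseteq k$, let $\partial\colon T(F)\to H^1(F,A)$ be the connecting homomorphism. The fibre $W_a$ over $a\in T(F)$ is the twist of $M/H_0$ by $\partial(a)$.

For a slot block $i$, the space $M_i/C_i$ is the conjugacy class of $z_i$, on which $\mu_2$ acts by sign. Let $\partial_i(a)\in(F\otimes K_i)^*/(F\otimes K_i)^{*2}$ be the corresponding component of $\partial(a)$, and put $d_i(a)=z_i^2\,\partial_i(a)$. Then
\begin{equation}\label{eq:fibre}
W_a=W'_a\times\prod_i\Res_{F\otimes K_i/F}\{z\in D_i\otimes_kF\mid \Trd z=0,\ z^2=d_i(a)\}.
\end{equation}
The product runs over the Galois orbits of slot blocks. The factor $W'_a$ is a twist of $M'/H'_0$, where a prime denotes the product over the diagonal and norm blocks.

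We call $a\in T(k)$ \emph{admissible} if no $d_i(a)$ is a square in $K_i$.

In case (II), each $\partial_i$ is induced by a character $\chi_i$ of the split torus $T$. The \emph{colouring system of $X$} is $(T,(\chi_i),(d_i))$ with $d_i=z_i^2$. Its colourings are the classes of admissible points modulo squares.

We say that a finite extension $E/k$ \emph{splits $M$} if $E\otimes K_i$ splits $D_i$ for all $i$. By (F1), this holds when $[E:k]$ is divisible by every $n_i[K_i:k]$.

\begin{lemma}\label{lem:norms}
Let $a\in T(k)$ and let $F\supseteq k$ be a field. Let $u\in T(F)$ be a product of norms from groups $T(F\otimes E)$, where the fields $E$ split $M$. Then $W'_{au}$ has an $F$-point.
\end{lemma}

\begin{proof}
We first show that $H^1(F,Z(M'))\to H^1(F,A')$ is onto for every field $F\supseteq k$. By Shapiro's lemma we may treat one block at a time, over a field $F\supseteq K_J$.

For a norm block, the map $Z(M_J)=\mu_{2b}\to A_J$ is the $b$-th power. On $H^1$ it induces the projection of $F^*/F^{*2b}$ onto $F^*$ modulo norms from $F\otimes K_i(z_i)$, which is onto.

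For a diagonal block, it suffices to show that $Z(H_J)$ is a direct factor of $Z(M_J)$. If some $i\in J$ is defined over $K_J$, the projection to that factor gives a retraction. Otherwise $J$ is one Galois orbit of size $2$ or $3$, and $M_J=\Res_{K_i/K_J}(H_J\otimes K_i)$. The norm $Z(M_J)\to Z(H_J)$ restricts to multiplication by $|J|$ on $Z(H_J)$, so we need $|J|$ to be prime to $n$. If $|J|=3$, then $n=2$. If $|J|=2$, we are in case (I), and the anisotropic group $H_J$ is $\SL_1(D)$ by (F3). As $D$ remains a division algebra over the quadratic extension $K_i$, its degree $n$ is odd by (F1). This proves the surjectivity.

The map $H^1(F,Z(M'))\to H^1(F,M')$ is a product of projections from $(F\otimes K_i)^*$ modulo $n_i$-th powers to $(F\otimes K_i)^*$ modulo reduced norms. Its kernel is therefore a subgroup. This kernel contains the classes defined over $k$, by (F2). It also contains the corestrictions from $F\otimes E$, since norms from splitting fields are reduced norms.

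Now $\partial$ takes norms to corestrictions. Applying the surjectivity over $k$ and over the factors of each $F\otimes E$, we see that the $A'$-component of $\partial(au)$ lifts to a class $\zeta$ in this kernel. The group $Z(M')$ acts on $M'/H_0'$ in the same way by left translation and through $A'$. Thus $W'_{au}$ is the twist of $M'/H'_0$ by the $M'$-torsor induced by $\zeta$, and this torsor is trivial.
\end{proof}

\begin{lemma}\label{lem:fibres}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For $a\in T(k)$, the set $W_a(k)$ is nonempty if and only if $a$ is admissible. In that case all its points are $R$-equivalent.
\item Let $a(\tau)\in T(k(\tau))$ take admissible values $a$ and $a'$ at two points of $\P^1(k)$. If $W_{a(\tau)}$ has a $k(\tau)$-point, then the points of $W_a(k)$ and of $W_{a'}(k)$ are $R$-equivalent in $W^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The factor $W'_a$ has a $k$-point by Lemma~\ref{lem:norms}. The stabilizer of this point in $M'$ is a form of $H'_0$, so it is simply connected semisimple. By (F2), $M'(k)$ acts transitively on $W'_a(k)$. By (F3), all points of $W'_a(k)$ are then $R$-equivalent.

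Consider a slot factor in \eqref{eq:fibre}. If $d_i(a)$ is a square, every solution of $z^2=d_i(a)$ in the division algebra $D_i$ is a nonzero scalar, so its trace is not zero. If $d_i(a)$ is not a square, then $K_i(\sqrt{d_i(a)})$ embeds in $D_i$ by (F1), since $n_i$ is even. By the Skolem--Noether theorem all solutions are conjugate under $D_i^*$. They are $R$-equivalent because $\GL_1(D_i)$ is open in an affine space.

(ii) The group $M\times\widetilde T^0$ is unirational. Its $k$-points that are $R$-equivalent to $1$ therefore form an open subgroup. Since $W$ is homogeneous, the $R$-equivalence classes in $W(k)$ are open.

As $\pi$ is smooth, every fibre over a point close to $a$ contains a point close to $W_a(k)$. By (i), all $k$-points of such a fibre are $R$-equivalent to those of $W_a(k)$. The same holds near $a'$. The given $k(\tau)$-point is a rational curve which joins a fibre near $a$ to a fibre near $a'$.
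\end{proof}

\section{\texorpdfstring{$p$}{p}-adic fields}\label{sec:padic}

In this section $k$ is a $p$-adic field with $p$ odd. A rational curve in $T$ joining two admissible points may pass through points that are not admissible, and then it does not lift to $W$. We shall construct a curve on which the square classes jump directly from their initial to their final values. The jump occurs on a circle that carries no point of odd degree.

\begin{lemma}\label{lem:subfield}
Let $K$ be a $p$-adic field, let $d,d'\in K^*$ be nonsquares, and let $b\ge1$. There is an extension $K'/K$ of degree $b$ in which $d$ and $d'$ remain nonsquares.
\end{lemma}

\begin{proof}
If $K(\sqrt d)$ and $K(\sqrt{d'})$ are both ramified, take $K'$ unramified. Otherwise we may assume that $K(\sqrt d)$ is unramified, so that no uniformizer of $K$ is a norm from it. The uniformizers generate $K^*$, so some uniformizer $\varpi$ is not a norm from $K(\sqrt{d'})$. Let $K'$ be generated by a root of $x^b+(-1)^b\varpi$. Then $\varpi$ is a norm from $K'$, so $K'$ contains neither quadratic extension.
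\end{proof}

\begin{proposition}\label{prop:padic}
The standard fibration induces a bijection from $W^c(k)/R$ onto the set of classes in $T(k)/R$ that contain an admissible point.
\end{proposition}

\begin{proof}
Every class of $W^c(k)/R$ meets $W(k)$. Let $a,a'\in T(k)$ be admissible and $R$-equivalent. By Lemma~\ref{lem:fibres}, it suffices to find a curve $a(\tau)$ through $a$ and $a'$ such that $W_{a(\tau)}$ has a $k(\tau)$-point.

\emph{Step 1: the curve.} Put $n=\prod_in_i[K_i:k]$. For any finite $E/k$, the group $E^*$ is generated by uniformizers. Each of them is the norm of a uniformizer from a totally ramified extension of degree $n$. Using (F5), and changing the signs of cocharacters if necessary, we can write
\[
a'=a\prod_\nu N_{E_\nu/k}\bigl(\lambda_\nu(e_\nu)\bigr),
\]
where each $E_\nu$ splits $M$ and $e_\nu$ is a uniformizer of $E_\nu$. Let $r_\nu$ be the ramification index of $E_\nu/k$.

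For each slot block $i$, Lemma~\ref{lem:subfield} gives an extension $K_i'/K_i$ of degree $n_i/2$ in which $d_i(a)$ and $d_i(a')$ are nonsquares. Put
\[
q=2\prod_\nu r_\nu\prod_i[K'_i:k],\qquad q_\nu=q/r_\nu .
\]
Each $q_\nu$ is even. Define
\[
a(\tau)=a\prod_\nu N_{E_\nu/k}\left(\lambda_\nu\left(\frac{\tau^{q_\nu}+e_\nu}{(\tau+1)^{q_\nu}}\right)\right).
\]
Then $a(0)=a'$ and $a(\infty)=a$. By Lemma~\ref{lem:norms}, $W'_{a(\tau)}$ has a $k(\tau)$-point.

It remains to treat a slot block $i$. Write $K,K',D$ for $K_i,K'_i,D_i$, put $n_i=2b$, and let $d(\tau)\in K(\tau)^*$ represent $d_i(a(\tau))$.

\emph{Step 2: its values at points of odd degree.} Let $K''/K'$ have odd degree, and let $\tau_0\in K''$ with $\tau_0\neq-1$. Normalize the valuation $v$ by $v(k^*)=\Z$. The power of $2$ dividing $q$ is larger than the one dividing $[K'':k]$, so $v(\tau_0)\ne1/q$. Hence the number
\[
v(\tau_0^{q_\nu})-v(e_\nu)=(q\,v(\tau_0)-1)/r_\nu
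\]
is nonzero, and its sign does not depend on $\nu$.

Since $p$ is odd, principal units are squares in every factor of $E_\nu\otimes K''$. So either $\tau_0^{q_\nu}+e_\nu$ is a square for all $\nu$, or it is $e_\nu$ times a square for all $\nu$. It follows that $a(\tau_0)$ is congruent to $a$ or to $a'$ modulo $T(K'')^2$. The classes $d_i(a)$ and $d_i(a')$ are nonsquares in $K'$, hence in $K''$. Therefore $d(\tau_0)$ is a nonsquare in $K''$ for all but finitely many $\tau_0\in K''$.

\emph{Step 3: lifting.} By Step 2, $F=K'(\tau)(\sqrt{d(\tau)})$ is a field of degree $2b$ over $K(\tau)$. We claim that it splits $D$. By (F1), the class of $D\otimes_KK'$ has order $2$.

If $K'$ is not algebraically closed in $F$, then $F$ contains a quadratic extension of $K'$, and the claim follows. Otherwise $F$ is the function field of a smooth projective geometrically integral $K'$-curve. If this curve had a point over an extension $K''$ of odd degree, it would have infinitely many, by the implicit function theorem. This contradicts Step 2. So all its closed points have even degree, and the claim follows from (F4).

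Thus $F$ embeds in $D\otimes_KK(\tau)$. The image $z$ of $\sqrt{d(\tau)}$ satisfies $z^2=d(\tau)$ and $\Trd z=0$. By \eqref{eq:fibre}, $W_{a(\tau)}$ has a $k(\tau)$-point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
We may assume that $X(k)\neq\emptyset$, replace $X$ by $W^c$, and arrange that $\pi$ extends to a morphism $W^c\to T^c$. Take two Brauer equivalent points. After moving them within their $R$-equivalence classes, we may assume that they lie in $W$. Their images in $T^c$ are Brauer equivalent, hence $R$-equivalent by (F5). By Proposition~\ref{prop:padic} the two points are $R$-equivalent. This proves the first assertion.

Suppose that $G$ is an inner form of a split group. Then $S$ is split and $K_i=k$, so the last part of Lemma~\ref{lem:centre} applies with the same proof. We may thus take $T$ split, and then $T(k)/R$ is trivial.

If $X_{\kb}$ is wonderful, the classes of its colors form a basis of $\Pic(X_{\kb})$ and generate the nef cone \cite{Bri}. The Galois group permutes this basis. Since $X_{\kb}$ is rational, $\Br(X)=\Br(k)$, and the first assertion applies.
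\end{proof}

\section{Iterated Laurent series}\label{sec:laurent}

In \S\S\,\ref{sec:moves}--\ref{sec:proof2} we are in case (II). The group $k^*$ is the product of $s^\Z t^\Z$ and a divisible group. A quaternion algebra $(d,x)$ is nonsplit exactly when $d$ and $x$ are independent modulo squares. The same description applies to every finite extension of $k$.

The \emph{colouring} of a point $w\in W(k)$ is the class of $\pi(w)$ modulo squares. By Lemma~\ref{lem:fibres}, every colouring of the system occurs in this way. We write $\KK$ for the set of Kempe classes.

\subsection{Kempe moves come from rational curves}\label{sec:moves}

\begin{proposition}\label{prop:moves}
Two points of $W(k)$ whose colourings lie in the same Kempe class are $R$-equivalent in $W^c$.
\end{proposition}

\begin{proof}
Put $n=2\prod n_i$. For $x\in\{s,t,st\}$, the field $E_x=k(x^{1/n})$ is cyclic of degree $n$ over $k$ and splits $M$. Given an admissible $a$, a cocharacter $\lambda$ and $e\in E_x^*$, put
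\[
\nu(\tau)=N_{E_x/k}(1+\tau(e-1)),\qquad a(\tau)=a\,\lambda(\nu(\tau)).
\]
This curve joins $a$ to $a\,\lambda(N_{E_x/k}(e))$. By Lemma~\ref{lem:norms}, $W'_{a(\tau)}$ has a $k(\tau)$-point. So does the slot factor $i$ if $\langle\chi_i,\lambda\rangle$ is even, because $d_i(a(\tau))=d_i(a)$ in that case.

The norms from $E_s$ and $E_t$ generate $k^*$. Taking $\lambda$ divisible by $2$ and applying Lemma~\ref{lem:fibres}, we find that points with the same colouring are $R$-equivalent.

Now suppose that $a$ and $a\lambda(x)$ are both admissible. Take $e=x^{1/n}$, whose norm is $x$ times a square. Let $i$ be a slot block with $\langle\chi_i,\lambda\rangle$ odd, and put $d=d_i(a)$ and $n_i=2b$. Neither $d$ nor $dx$ is a square. Hence $d$ and $y=x^{1/b}$ are independent modulo squares in $K'=k(y)$. The classes $(d,y)$ and $[D_i\otimes K']$ both have order $2$ in $\Br(K')$, so they are equal.

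The algebra $E_x\otimes K'$ is a product of copies of $E_x$, and $E_x$ contains $K'(\sqrt y)$. Thus $\nu(\tau)$ is a norm from $K'(\sqrt y)(\tau)$ to $K'(\tau)$, and
\[
[D_i\otimes K'(\tau)]=(d\,\nu(\tau),\,y).
\]
So $D_i$ is split by $K'(\tau)(\sqrt{d\,\nu(\tau)})$, which is a field of degree $2b$ over $k(\tau)$. This field embeds in $D_i\otimes k(\tau)$, giving a $k(\tau)$-point of the slot factor. We conclude by Lemma~\ref{lem:fibres}.
\end{proof}

\subsection{An invariant of zero-cycles}\label{sec:fixed}
Let $\Lambda=\Gal(k(\sqrt s,\sqrt t)/k)\simeq(\Z/2)^2$. Its character group is $\Lambda^\vee=k^*/k^{*2}$. For a projective complex $\Lambda$-variety $V$, let $V^{\rm tw}$ be the $k$-variety obtained by twisting $V$ by this extension. Every complex point of $V^\Lambda$ defines a $k$-point of $V^{\rm tw}$.

\begin{proposition}\label{prop:fixed}
Let $V$ be a smooth projective complex $\Lambda$-variety, and let $\phi$ be a map from $V^\Lambda(\C)$ to a set $\KK$. Assume that, for each $g\ne1$ in $\Lambda$, two points of $V^\Lambda$ in the same connected component of $V^g$ have the same image under $\phi$. Then there is a homomorphism $\CH_0(V^{\rm tw})\to\F_2[\KK]$ sending each $y\in V^\Lambda(\C)$ to $[\phi(y)]$.
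\end{proposition}

\begin{proof}
Let $\T=\Gm^2$, with coordinates $\sqrt s,\sqrt t$, and view $\Lambda$ as its $2$-torsion subgroup. The torus $\T$ acts on $\mathcal Y=(V\times\T)/\Lambda$. The generic fibre $V_0$ of $\mathcal Y\to\T/\Lambda$ is the twist of $V$ over $k_0=\C(s,t)$.

\emph{Step 1: a homomorphism on $\CH_2(\mathcal Y)$.} By \cite[Thm.~1]{FMSS}, $\CH_2(\mathcal Y)$ is the group of $\T$-stable $2$-cycles, modulo divisors of $\T$-eigenfunctions on $\T$-stable threefolds. The stable surfaces correspond to the $\Lambda$-orbits of points of $V$. The relations are the divisors of semi-invariant functions $f$ on curves $C\subseteq V$ whose components are permuted transitively by $\Lambda$.

Send a fixed point $y$ to $[\phi(y)]$ and every other orbit to $0$. Let $\widetilde C$ be the normalization of $C$. The order of $f$ is constant on the orbits in $\widetilde C$, and the nontrivial orbits have even size. So the divisor of $f$ is sent to
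\[
\sum_{y\in\widetilde C^\Lambda}\ord_y(f)\,[\phi(y)] ,
\]
where $\phi(y)$ is the value of $\phi$ at the image of $y$ in $V$.

If $\widetilde C^\Lambda$ is empty, this sum is zero. Otherwise $\widetilde C$ is connected, and some $g\neq1$ acts trivially on the tangent line at a fixed point. Then $g$ acts trivially on $\widetilde C$, so $C\subseteq V^g$ and all the $\phi(y)$ are equal. The sum of the coefficients is congruent modulo $2$ to the degree of the divisor of $f$, which is zero. We have thus defined a homomorphism $\CH_2(\mathcal Y)\to\F_2[\KK]$.

\emph{Step 2: passage to the generic fibre.} The group $\CH_0(V_0)$ is the quotient of $\CH_2(\mathcal Y)$ by the classes of the surfaces $Y$ that do not dominate $\T/\Lambda$. Such a surface lies over the zero set of a nonzero Laurent polynomial $h$. Choose a cocharacter $\lambda$ of $\T$ for which the monomials of $h$ have distinct weights. As $u\to0$, the translate of $h$ by $\lambda(u)$ tends, after rescaling, to a monomial, which has no zeros. So the closure in $\mathbb A^1\times\mathcal Y$ of the family $\lambda(u)Y$ has empty fibre over $0$, and $[Y]=0$. Hence $\CH_0(V_0)=\CH_2(\mathcal Y)$.

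\emph{Step 3: passage to $k$.} Embed $k$ in $k'=k_0((\alpha))((\beta))$ by $s\mapsto s\alpha^2$ and $t\mapsto t\beta^2$. This identifies $V^{\rm tw}\otimes_kk'$ with $V_0\otimes_{k_0}k'$, compatibly with the points coming from $V^\Lambda$. Compose the base change map $\CH_0(V^{\rm tw})\to\CH_0(V_0\otimes k')$ with specialization at $\beta=0$ and then at $\alpha=0$ \cite[\S\,20.3]{Ful}. The result is a map to $\CH_0(V_0)$ which preserves these points, and we apply Steps 1 and 2.
\end{proof}

\subsection{Proof of Theorem~\ref{th:2}}\label{sec:proof2}
Embed $\Lambda$ in $\PGL_2(\C)$. Then $\mathfrak{sl}_2$ is the sum of three lines $\C\sigma_x$, for $1\ne x\in\Lambda^\vee$, where $\sigma_x^2=1$ and $\Lambda$ acts on $\sigma_x$ by the character $x$. The twist of the matrix algebra is $Q=(s,t)$. Its elements of trace zero are spanned by the $\sqrt x\,\sigma_x$.

Let $\Sigma=\{\sigma\in\mathfrak{sl}_2\mid\sigma^2=1\}$. Number the slot blocks $1,\dots,m$, and represent each $d_i$ by a monomial in $s$ and $t$. Let $\Delta\subseteq\{\pm1\}^m$ be the image of the $2$-torsion subgroup $T[2]$ under $(\chi_1,\dots,\chi_m)$. Put $Y=\Sigma^m/\Delta$, and let $\Lambda$ act by
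\[
g\cdot(\sigma_1,\dots,\sigma_m)=\bigl(d_i(g)\,g\sigma_ig^{-1}\bigr)_i .
\]
The variety $Y$ is a finite \'etale cover of $(\Sigma/{\pm1})^m$, and $\Sigma/{\pm1}$ is the complement of a conic in $\P(\mathfrak{sl}_2)$. Let $V\supseteq Y$ be a $\Lambda$-equivariant resolution of the normalization of $\P(\mathfrak{sl}_2)^m$ in $\C(Y)$. The fixed points of $\Lambda$ in $\P(\mathfrak{sl}_2)$ are the three points $[\sigma_x]$, and they are not on the conic. Hence $V^\Lambda=Y^\Lambda$.

\emph{Fixed points have a Kempe class.} We identify $T(k)/T(k)^2$ with $\operatorname{Hom}(\Lambda,T[2])$. A fixed point $y$ is represented by $(\pm\sigma_{x_i})_i$, where the $x_i$ are nontrivial characters such that $((d_ix_i)(g))_i\in\Delta$ for all $g$. This says that $x_i=d_i\chi_i(c)$ for some colouring $c$.

The colouring $c$ is determined up to a homomorphism from $\Lambda$ to the kernel of $T[2]\to\Delta$. Multiplying by such a homomorphism amounts to at most two Kempe moves. So $y$ has a well-defined Kempe class $\phi(y)$.

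Let $y,y'$ be fixed points in the same connected component of $V^g$, where $g\ne1$, and let $c,c'$ be associated colourings. This component is smooth, hence irreducible, so its intersection with $Y$ is connected. On this intersection, the element of $\Delta$ by which $g$ acts on the fibres of $\Sigma^m\to Y$ is constant. Thus $c(g)$ and $c'(g)$ have the same image in $\Delta$.

After changing the choice of $c'$, we may assume that $c(g)=c'(g)$. Then $c'=c\,\lambda(x)$ for some cocharacter $\lambda$, where $x$ is the nontrivial character killing $g$. So $\phi(y)=\phi(y')$, and Proposition~\ref{prop:fixed} gives a homomorphism $\CH_0(V^{\rm tw})\to\F_2[\KK]$.

\emph{A rational map $W\dashrightarrow V^{\rm tw}$.} Let $F=k(W)$, let $a\in T(F)$ be the image of the generic point, and put $\delta_i=d_i\chi_i(a)$. By \eqref{eq:fibre}, $D_i\otimes F$ contains an element of trace zero and square $\delta_i$. Over $F(\sqrt{\delta_i})$ its eigenspaces have dimension $b=n_i/2$, so the index of $D_i$ over this field divides $b$. Since $b[D_i]=[Q]$, this field splits $Q$.

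We can therefore choose $z'_i\in Q\otimes F$ with $\Trd z'_i=0$ and $z_i'^2=\delta_i$. Choose a square root $\sqrt a\in T(\overline F)$. The tuple
\[
\Bigl(z'_i\big/\bigl(\sqrt{d_i}\,\chi_i(\sqrt a)\bigr)\Bigr)_i\in\Sigma^m(\overline F)
\]
is invariant modulo $\Delta$ under the twisted Galois action. It defines a morphism $\rho$ from a dense open subset $W^\circ\subseteq W$ to the twist of $Y$. We shrink $W^\circ$ so that the $z'_i$ are regular on it.

Let $w\in W^\circ(k)$ have colouring $c$. Write $\pi(w)=a_0u^2$, where $u\in T(k)$ and the coordinates of $a_0$ are monomials in $s$ and $t$. Put $x_i=d_i\chi_i(a_0)$. The elements $z_i'(w)/\chi_i(u)$ and $\sqrt{x_i}\,\sigma_{x_i}$ of $Q$ both have trace zero and square $x_i$, so they are conjugate under $Q^*$. The group $\GL_1(Q)^m$ acts on the twist of $Y$ and is open in an affine space. Hence $\rho(w)$ is $R$-equivalent to a fixed point $y$ for which $\phi(y)$ is the Kempe class of $c$.

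\emph{Conclusion.} The composite
\[
\CH_0(W^c)\xrightarrow{\ \rho_*\ }\CH_0(V^{\rm tw})\longrightarrow\F_2[\KK]
\]
sends each point of $W^\circ(k)$ to the Kempe class of its colouring. The points of $W(k)$ with a given colouring form a nonempty open set, so they meet $W^\circ$. Every $R$-equivalence class of $W^c(k)$ meets $W^\circ$ as well.

By Proposition~\ref{prop:moves}, there is therefore a well-defined surjection $\KK\to W^c(k)/R$. The displayed map shows that it is injective, and that points in distinct classes are linearly independent in $\CH_0(W^c)/2$. Since $X$ is stably birational to $W^c$, the theorem follows. \qed

\subsection{The varieties attached to graphs}
The group $\Gm^\VV\times\PGL_1(Q)^\EE$ acts on $W_\GG$ by
\[
(r,g)\cdot(a,z)=\bigl((r_v^2a_v)_v,\ (r_ur_v\,g_ez_eg_e^{-1})_{e=\{u,v\}}\bigr).
\]
Over $\kb$, the torus acts transitively on the coordinates $a$, and the fibres are products of copies of $\PGL_2/\Gm$. So $W_\GG$ is a spherical homogeneous space.

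\begin{proof}[Proof of Theorem~\ref{th:3}]
(i) Over a field splitting $Q$, the equation of an edge becomes $x_e^2+y_ey'_e=a_ua_v$. Solving for $y'_e$ shows that $W_\GG$ is then rational. Let $F_Q$ be the function field of the conic attached to $Q$. Then $\Pic(X_{\GG,\kb})$ is stably permutation as a module over the absolute Galois group of $F_Q$.

This group surjects onto the absolute Galois group of $k$, and the kernel acts trivially on the Picard group. Taking invariants under the kernel shows that the module is stably permutation over $k$. Its first cohomology therefore vanishes over every field $F\supseteq k$. Since $X_{\GG,\kb}$ is rational, the Hochschild--Serre spectral sequence gives the assertion on Brauer groups.

(ii) If $X_\GG$ has a $k$-point, so does its dense open subset $W_\GG$. The equations $\Trd z=0$, $z^2=d$, with $d\in k^*$, have a solution in $Q$ exactly when $d$ is not a square. So $W_\GG(k)\ne\emptyset$ if and only if $\GG$ has a proper colouring with values in $k^*/k^{*2}$. This group has order $4$.

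(iii) Translate the coordinates $a$ by those of a rational point. The projection $W_\GG\to\Gm^\VV$ then has the shape of a standard fibration, with one slot block for each edge. The proof of Theorem~\ref{th:2} applies to it. Undoing the translation, its colouring system is given by $\chi_e(a)=a_ua_v$ and $d_e=1$, and the colourings are the proper $4$-colourings of $\GG$.

A Kempe move multiplies the colours on a subset $\mathcal S\subseteq\VV$ by a class $x\neq1$. The result is proper if and only if no edge with $c_uc_v=x$ has exactly one end in $\mathcal S$. This means that $\mathcal S$ is a union of connected components of the two subgraphs spanned by the pairs of colours $\{y,yx\}$. So Kempe moves and Kempe changes generate the same equivalence relation. Hence $X_\GG(k)/R$ has $\kappa$ elements, and representatives $x_1,\dots,x_\kappa$ are linearly independent in $\CH_0(X_\GG)/2$.

Let $P$ be a closed point with residue field $E$. If $[E:k]$ is even, then $E$ splits $Q$, so $X_{\GG,E}$ is rational and $[P]=[E:k][x_1]$. Working over a quadratic extension, we likewise get $2[x_j]=2[x_1]$ for all $j$.

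If $[E:k]$ is odd, then $E$ is isomorphic to $\C((s))((t))$, the algebra $Q_E$ is nonsplit, and $k^*/k^{*2}\to E^*/E^{*2}$ is bijective. By the description of $R$-equivalence over $E$, the $E$-point defined by $P$ is $R$-equivalent to some $x_j$. So $[P]=[E:k][x_j]$.

Thus $\CH_0(X_\GG)$ is generated by $[x_1]$ and the classes $[x_j]-[x_1]$, which are killed by $2$. Their independence modulo $2$ gives the stated isomorphism.
\end{proof}

\begin{example}\label{ex:frozen}
Let $\GG$ have vertex set $\{1,2,3\}\times\{1,2,3,4\}$, two vertices being adjacent when both their coordinates differ. This is a standard example in the study of Kempe changes; see \cite{Moh}. Colour each vertex by its second coordinate. Any two colour classes span a hexagon, so Kempe changes can only permute the colours. The colouring by the first coordinate therefore lies in another Kempe class.

A disjoint union of $r$ copies of $\GG$ has at least $2^r$ Kempe classes. Over $\C((s))((t))$, the corresponding variety has at least $2^r$ classes for $R$-equivalence, although all its rational points are Brauer equivalent. In particular it is not stably rational. Over a $p$-adic field with $p$ odd, the variety of the same graph has a single class, by Theorem~\ref{th:1}.
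\end{example}

\begin{example}
Let $k=\Q_2$ and let $\GG$ be the complete graph on $9$ vertices. The field $\Q_2$ has $8$ square classes, while a cubic extension of it has $32$. The proof of Theorem~\ref{th:3}(ii) shows that $X_\GG$ has no $\Q_2$-point but has a point over every cubic extension. It also has a point over every quadratic extension, since these split $Q$. So a form of a spherical variety can have a zero-cycle of degree one and no rational point. For homogeneous spaces with finite stabilizers, this phenomenon was found by Florence \cite{Flo}.
\end{example}

\end{document}
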